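\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ell}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\title{Smooth Harmonic Maps into Almost Round Ellipsoids\\ from Arbitrary Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every closed Riemannian manifold of dimension $3\le n\le 6$ has a smooth nonconstant harmonic map into some round sphere. For $n\ge7$ the known general constructions of harmonic maps into positively curved targets allow singularities. We show that smooth maps exist in every dimension $n\ge3$ if the sphere is replaced by an almost round ellipsoid. For fixed $\eps>0$, every closed Riemannian manifold of dimension at least three has a smooth nonconstant harmonic map into $\{y:\sum_{i=0}^N(1+\eps i/N)y_i^2=1\}$ for all large $N$.

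If the axes may depend on the manifold, we obtain a harmonic \emph{embedding} that is almost isometric and is equivariant under all isometries. The metric on the domain is arbitrary and is not perturbed. Both results come from choosing a density so that an ellipsoid passes exactly through the image of the manifold under finitely many eigenfunctions of the weighted Laplacian. The case of an exactly round target remains open.
\end{abstract}

\section{Introduction}

A map between Riemannian manifolds is harmonic if it is a critical point of the Dirichlet energy. When the target has nonpositive curvature, Eells and Sampson \cite{ES} showed that every homotopy class contains a smooth harmonic map. When the target is positively curved and the domain has high dimension, it is difficult to produce even one smooth nonconstant harmonic map. This is the problem we consider, for an arbitrary closed domain with a given metric.

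One line of work avoids the difficulty by restricting or changing the domain. With enough symmetry the equation reduces to an ordinary differential equation \cite{Smith}. In dimension at least three every homotopy class has a harmonic representative after a conformal change of the domain metric \cite{EF}. Neither method applies to a general fixed metric.

A second line of work is variational. Karpukhin and Stern \cite{KS} constructed nonconstant stationary harmonic maps from any closed manifold of dimension $n\ge3$ into a large class of targets, which includes spheres and almost round ellipsoids of dimension at least three. These maps are smooth away from a singular set, and for spheres of large dimension they are smooth if $n\le5$. Vinokurov \cite{V} showed that maximizing any eigenvalue of a weighted Laplacian yields a harmonic map into a sphere whose singular set has dimension at most $n-7$. This gives smooth maps for $n\le6$. He also showed that the maximizers can be singular for every $n\ge7$, so that regularity theory alone cannot remove the restriction. We know of no earlier result giving smooth nonconstant harmonic maps from every closed manifold of dimension $n\ge7$ into spheres or ellipsoids.

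A third line of work embeds a manifold by eigenfunctions \cite{BBG,Por}. These embeddings are smooth and almost isometric in every dimension, and they can be corrected to be exactly isometric \cite{WZ}. In general their images do not lie on a quadric. In this paper we correct a spectral embedding so that its image does lie on an ellipsoid, which makes it harmonic.

\subsection{Illustrative example: the role of dimension seven}

The map $u(x)=x/|x|$ on $\R^n$ solves $\Delta u=(n-1)|x|^{-2}u$, where $\Delta$ is the nonnegative Laplacian. By Hardy's inequality, $\Delta-(n-1)|x|^{-2}$ is nonnegative exactly when $n-1\le(n-2)^2/4$, which for $n\ge3$ means $n\ge7$. From dimension seven onward, therefore, a bound on the number of negative eigenvalues does not exclude this singularity. We work instead with densities that are uniformly close to a constant, and we spread the map over a narrow band of eigenvalues. The width of the band becomes the eccentricity of the target.

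\subsection{Contributions}

\paragraph{Harmonic embeddings}
Every closed Riemannian manifold of dimension $n\ge3$ has a smooth, almost isometric harmonic embedding into an ellipsoid whose axes are as nearly equal as we wish (Corollary~\ref{cor:embed}). The dimension of the ellipsoid is controlled by the Ricci curvature, injectivity radius and volume of the domain.

\paragraph{Targets fixed in advance}
Our main result, Theorem~\ref{thm:main}, gives a smooth nonconstant harmonic map into \emph{every} ellipsoid whose coefficients fill a given interval finely enough. In particular one explicit sequence of targets, with sectional curvature as close to one as we wish, serves for all domains.

\paragraph{What is not proved}
We do not obtain smooth maps into an exactly round sphere for $n\ge7$. We also do not claim that the maps of Theorem~\ref{thm:main} are embeddings.

\subsection{Outline}

Section~\ref{sec:bg} fixes notation, records the standard facts we use, and states the problems. Section~\ref{sec:rel} relates harmonic maps to ellipsoid fitting and to critical densities. In Section~\ref{sec:fit} we solve the fitting problem and deduce the embedding theorem. Section~\ref{sec:fixed} treats prescribed ellipsoids. Three lemmas are proved in Appendix~\ref{app}.

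\section{Background and problem statements}\label{sec:bg}

\subsection{Notation}

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\ge3$, $\Delta=d^*d$, and integrals over $M$ use the Riemannian volume. A \emph{density} is a function $\nu\in L^\infty(M)$ with positive essential infimum. The eigenvalues and eigenfunctions of $\nu$ are given by
\[
\Delta\varphi_j=\lambda_j\nu\varphi_j,\qquad \int\nu\varphi_j\varphi_k=\delta_{jk},\qquad 0=\lambda_0<\lambda_1\le\lambda_2\le\cdots .
\]
The $\varphi_j$ lie in $W^{2,p}$ for every finite $p$. For $a\in(0,\infty)^N$ we write
\[
\Ell_a=\Big\{y\in\R^N:\sum_i a_iy_i^2=1\Big\},
\]
with the metric induced from $\R^N$. A smooth map $u:M\to\Ell_a$ is harmonic if and only if $\Delta u$ is everywhere parallel to the normal vector $(a_iu_i)_i$. Rescaling the domain or the target by a constant preserves harmonicity.

\subsection{Perturbation of eigenvalues}

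We use two standard facts.
\begin{enumerate}
\item[(E1)] Let $\lambda$ be an eigenvalue of $\nu$ and let $h\in L^\infty$. The eigenvalues of $\nu+th$ near $\lambda$ form analytic branches in $t$. Their slopes at $t=0$ are the eigenvalues of the form $\varphi\mapsto-\lambda\int h\varphi^2$ on the eigenspace, relative to $\int\nu\varphi^2$ \cite[Chapter VII]{Kato}.
\item[(E2)] Each $\lambda_j$ is continuous under weak-$*$ convergence of densities with values in $[1/2,3/2]$. This follows from the min-max principle, because $\{\varphi^2:\|\varphi\|_{H^1}\le1\}$ is precompact in $L^1$.
\end{enumerate}

\subsection{Manifolds at large scale}

\begin{definition}
The manifold $M$ is \emph{$\rho$-flat} if $|\mathrm{Ric}|\le\rho^{-2}$ and its injectivity radius is at least $\rho$. A \emph{flattening sequence} is a sequence of $\rho_i$-flat manifolds $M_i$ with $\rho_i\to\infty$.
\end{definition}

Every $M$ becomes $\rho$-flat when its metric is multiplied by a large constant. For $\rho$ larger than a constant depending on $n$, unit balls carry harmonic coordinates in which the metric is uniformly elliptic and uniformly bounded in $C^{1,1/2}$ \cite{And}. We always take $\rho$ this large and define H\"older norms in these charts. After increasing this lower bound on $\rho$, the following hold with $C=C(n)$.
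\begin{enumerate}
\item[(G1)] The heat kernel satisfies $0<p_t(x,y)\le Ct^{-n/2}e^{t/2}e^{-d(x,y)^2/(5t)}$ for all $t>0$. This is the Li--Yau bound \cite{LY} combined with Croke's volume bound \cite{Cr}.
\item[(G2)] $\|f\|_{C^{1,1/2}}\le C(\|f\|_\infty+\|\Delta f\|_\infty)$, by interior $W^{2,p}$ estimates in the harmonic charts.
\item[(G3)] Let $M_i$ be a flattening sequence and $x_i\in M_i$. A subsequence of $(M_i,x_i)$ converges to $(\R^n,0)$ in the pointed $C^{1,1/2}$ topology \cite{And}. In the charts realizing this convergence, the heat kernels converge pointwise to the Euclidean heat kernel \cite{Ding}.
\end{enumerate}
We call the charts in (G3) \emph{limit charts}.

\subsection{The problems}

\paragraph{Smooth existence problem}
Find a sequence of closed positively curved manifolds, fixed in advance, such that every $M$ has a smooth nonconstant harmonic map into one of them.

\medskip
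It matters that the targets are fixed, since one can always choose a metric on a large sphere in which a given $M$ is totally geodesic. For domains of dimension at most six, the round spheres solve the problem \cite{KS,V}.

\paragraph{Embedding problem}
Does every $M$ have a harmonic embedding into an almost round ellipsoid?

\section{Relating harmonic maps, ellipsoid fitting, and critical densities}\label{sec:rel}

The link between extremal eigenvalues and harmonic maps into spheres is due to Nadirashvili \cite{N} and El Soufi and Ilias \cite{EI}. Petrides \cite{Pet} and Petrides and Tewodrose \cite{PT} extended it to combinations of eigenvalues and ellipsoids. We prove the version we need.

\begin{lemma}\label{lem:harm}
Let $\varphi_1,\dots,\varphi_N$ be eigenfunctions of a density $\nu$ with eigenvalues $b_j>0$. Suppose $\sum_j\theta_j\varphi_j^2\equiv c$, where $\theta_j\ge0$ and $c>0$. Then $\nu$ is smooth, and $u_j=(\theta_j/(cb_j))^{1/2}\varphi_j$ defines a smooth harmonic map $u:M\to\Ell_b$ whose differential vanishes nowhere.
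\end{lemma}

\begin{proof}
Whether or not the sum is constant, we have
\begin{equation}\label{eq:lap}
\Delta\sum_j\theta_j\varphi_j^2=2\nu\sum_j\theta_jb_j\varphi_j^2-2\sum_j\theta_j|d\varphi_j|^2 .
\end{equation}
Here the left side is zero, so $\nu=\sum\theta_j|d\varphi_j|^2\big/\sum\theta_jb_j\varphi_j^2$. The $\varphi_j$ are $C^{1,1/2}$. If they are $C^{k,1/2}$ then $\nu$ is $C^{k-1,1/2}$, and Schauder theory shows that they are $C^{k+1,1/2}$. So $\nu$ and $u$ are smooth, and $du\neq0$ because $\nu>0$. Finally $\sum b_ju_j^2=1$ and $\Delta u=\nu\,(b_ju_j)_j$.
\end{proof}

For the rest of the paper fix $\eps\in(0,1)$ and a nonzero function $w\ge0$ in $C_c^\infty((1,1+\eps))$. Define
\[
F(\nu)=\sum_jw(\lambda_j)\varphi_j^2,\qquad
S(\nu)=\sum_jf(\lambda_j),\qquad
f(\lambda)=-\int_\lambda^\infty \frac{w(t)}{t}\,dt .
\]
Both sums are finite. The function $f$ is nondecreasing, constant on $[0,1]$, and zero on $[1+\eps,\infty)$. Let $v_\nu$ be the map with components $(w(\lambda_j)/\lambda_j)^{1/2}\varphi_j$, where $j$ runs over the indices with $w(\lambda_j)>0$.

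\begin{proposition}\label{prop:rel}
Let $\nu$ be a density with $F(\nu)\not\equiv0$. The following are equivalent:
\begin{enumerate}
\item $\nu$ is a critical point of $S$ among densities with the same integral.
\item $F(\nu)$ is constant.
\item $v_\nu$ is a smooth harmonic map into $\{y:\sum_j\lambda_jy_j^2=c\}$ for some $c>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (E1) and the identity $\lambda f'(\lambda)=w(\lambda)$,
\begin{equation}\label{eq:DS}
\frac{d}{dt}\Big|_{t=0}S(\nu+th)=-\int hF(\nu).
\end{equation}
So 1 and 2 are equivalent. Lemma~\ref{lem:harm} shows that 2 implies 3. The converse holds because $\sum_j\lambda_j(v_\nu)_j^2=F(\nu)$.
\end{proof}

\section{A sufficient condition for ellipsoid fitting}\label{sec:fit}

On $\R^n$ the analogue of $F(1)$ is the constant
\[
c_0=(2\pi)^{-n}\int_{\R^n}w(|\xi|^2)\,d\xi .
\]
We show that this value can be attained exactly on every sufficiently flat manifold.

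\begin{theorem}\label{thm:fit}
There are $\rho_0$ and $\eta\in(0,1/2)$, depending only on $n$ and $w$, with the following property. Let $M$ be $\rho$-flat with $\rho\ge\rho_0$, and put $\B=\{\nu:\|\nu-1\|_\infty\le\eta\}$.
\begin{enumerate}
\item There is exactly one $\nu_0\in\B$ with $F(\nu_0)\equiv c_0$. It satisfies $\|\nu_0-1\|_\infty\le\eta/2$, and $\|\nu_0-1\|_\infty\to0$ as $\rho\to\infty$, uniformly in $M$.
\item The density $\nu_0$ is the unique maximizer of $S(\nu)+c_0\int\nu$ on $\B$.
\end{enumerate}
\end{theorem}

Making the diagonal of a spectral kernel constant by a perturbation is also the strategy of Donaldson's construction of balanced K\"ahler metrics \cite{D}. For finitely many points, Saunderson, Chandrasekaran, Parrilo and Willsky \cite{SCPW} fit an ellipsoid by inverting the entrywise square of a projector. Our linearized equation is likewise built from pointwise products of kernels. We invert it by passing to $\R^n$, where it becomes a convolution.

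\subsection{Spectral kernels and their limits}

Put $m=n+1$. A \emph{profile} is a function
\[
\chi(\lambda)=(1+\lambda)^{-2m}\,\psi\big(1/(1+\lambda)\big),\qquad\psi\in C^\infty([0,1]),
\]
with norm $\|\chi\|=\|\psi\|_{C^4}$. Every function in $C_c^\infty((0,\infty))$ is a profile. Since polynomials are dense in $C^4([0,1])$, the functions $(1+\lambda)^{-l}$ with $l\ge2m$ span a dense space of profiles. Set
\[
K^\chi_\nu(x,y)=\sum_j\chi(\lambda_j)\varphi_j(x)\varphi_j(y),\qquad
\kappa_\chi(r)=(2\pi)^{-n}\int_{\R^n}\chi(|\xi|^2)\cos(r\xi_1)\,d\xi .
\]
Let $\U=\{\nu:\|\nu-1\|_\infty<1/2\}$. Let $\mathcal X$ be the Banach space of kernels $K$ for which $K$, $\nabla_xK$, $\nabla_yK$ and $\nabla_x\nabla_yK$ are $C^{1/2}$ on $M\times M$. We write $R=(1+\Delta)^{-1}$, which is a contraction on every $L^p$. We write $\Gamma_l\in L^1(\R^n)$ for the function with Fourier transform $(1+|\xi|^2)^{-l}$.

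The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:smooth}
The map $\nu\mapsto K_\nu^\chi$ is $C^2$ from $\U$ to $\mathcal X$. It and its first two derivatives are bounded by $C(n)\|\chi\|$. Moreover, for $\nu\in\U$,
\begin{equation}\label{eq:eigbd}
\Big\|\sum_{\lambda_j\le2}z_j\varphi_j\Big\|_{C^{1,1/2}}\le C(n)\Big(\sum_j z_j^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:limit}
Let $M_i$ be a flattening sequence.
\begin{enumerate}
\item If $\|\nu_i-1\|_\infty\to0$ and $\chi$ is a profile, then
\[
K^\chi_{\nu_i}(x,y)-\kappa_\chi(d(x,y))\to0,\qquad
(\nabla_x\nabla_yK^\chi_{\nu_i})(x,x)-\tfrac1n\kappa_{\lambda\chi}(0)\,g\to0
\]
uniformly. Here $\lambda\chi$ denotes the function $\lambda\mapsto\lambda\chi(\lambda)$.
\item Put $W(\lambda)=\lambda w(\lambda)$. There is $k\in L^1(\R^n)$ with
\begin{equation}\label{eq:symbol}
\hat k(q)=(2\pi)^{-n}\int_{\R^n}\frac{W(|\xi|^2)-W(|\xi+q|^2)}{|\xi+q|^2-|\xi|^2}\,d\xi,
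\end{equation}
where the quotient means $-W'(|\xi|^2)$ if the denominator vanishes, such that the following holds. If $\|h_i\|_\infty\le1$ and $h_i\to h$ in $L^\infty_{\rm loc}$ in limit charts, then $DF(1)h_i\to k*h$ and $Rh_i\to\Gamma_1*h$ pointwise in these charts.
\end{enumerate}
\end{lemma}

\subsection{Inverting the linearization}

The integral \eqref{eq:symbol} has the form of Lindhard's response function for a free electron gas \cite{Lind}. Its integrand changes sign, because $W$ is not monotone. The next lemma is the place where we need $n\ge3$.

\begin{lemma}\label{lem:pos}
$\hat k(q)>0$ for every $q\in\R^n$.
\end{lemma}

\begin{proof}
Polar coordinates and an integration by parts give $\hat k(0)=(n/2-1)c_0>0$. By rotational symmetry it remains to treat $q=(2s,0,\dots,0)$ with $s>0$. Define
\[
\Omega(t)=\int_{\R^{n-1}}W(t^2+|\zeta|^2)\,d\zeta
=\frac{|S^{n-2}|}{2}\int_{t^2}^\infty W(\lambda)(\lambda-t^2)^{(n-3)/2}\,d\lambda .
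\]
Since $W\ge0$ and $n\ge3$, this is a nonincreasing function of $|t|$. The substitution $\xi=(t-s,\zeta)$ gives
\[
\hat k(q)=(2\pi)^{-n}\int_\R\frac{\Omega(t-s)-\Omega(t+s)}{4st}\,dt .
\]
The integrand is nonnegative. If it vanished identically then $\Omega$ would be periodic, whereas $\Omega$ is nonzero and has compact support.
\end{proof}

It is convenient to replace $F$ by $H=(1+\Delta)F$, so that $F=RH$. By \eqref{eq:lap},
\begin{equation}\label{eq:H}
H(\nu)=F(\nu)+2\nu B(\nu)-2E(\nu),
\end{equation}
where $B(\nu)(x)=K^W_\nu(x,x)$ and $E(\nu)(x)=\operatorname{tr}_g(\nabla_x\nabla_yK^w_\nu)(x,x)$. By Lemma~\ref{lem:smooth}, the maps $F$, $B$ and $E$ are $C^2$ from $\U$ to $C^{1/2}(M)$. Hence $H:\U\to L^\infty$ is $C^2$. All the bounds depend only on $n$ and $w$. By Lemma~\ref{lem:limit}, as $\rho\to\infty$ we have $F(1)\to c_0$ uniformly, while $B(1)$ and $E(1)$ both tend uniformly to $\kappa_W(0)>0$. Therefore
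\begin{equation}\label{eq:error}
\|H(1)-c_0\|_\infty\to0\qquad\text{as }\rho\to\infty .
\end{equation}

\begin{lemma}\label{lem:inv}
There are $\rho_1$ and $C_1$, depending only on $n$ and $w$, such that on every $\rho_1$-flat manifold and for every $\tau\ge0$ the operator $DH(1)+\tau$ is invertible on $L^\infty$, with inverse of norm at most $C_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:H} we can write $DH(1)h=2B(1)h+Qh$, where $Q:L^\infty\to C^{1/2}$ is uniformly bounded. For large $\rho$ the function $B(1)$ is bounded below by a positive constant. Since $Q$ is compact on $L^\infty$, the operator $DH(1)+\tau$ is Fredholm of index zero. It therefore suffices to bound it below uniformly.

If this is impossible, there are a flattening sequence, numbers $\tau_i\ge0$ and functions $h_i$ with $\|h_i\|_\infty=1$ and $\|(DH(1)+\tau_i)h_i\|_\infty\to0$. The $\tau_i$ are bounded because $DH(1)$ is, so we may assume $\tau_i\to\tau$. The functions
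\[
h_i'=-\frac{Qh_i}{2B(1)+\tau_i}
\]
are bounded in $C^{1/2}$ and satisfy $\|h_i-h_i'\|_\infty\to0$. Take limit charts centered at maximum points of $|h_i'|$. By the Arzel\`a--Ascoli theorem, a subsequence of $h_i$ converges in $L^\infty_{\rm loc}$ to a bounded continuous function $h$ with $|h(0)|=1$.

Applying $R$ shows that $DF(1)h_i+\tau_iRh_i\to0$ uniformly. Lemma~\ref{lem:limit} then gives $(k+\tau\Gamma_1)*h=0$. By Lemma~\ref{lem:pos} the Fourier transform of $k+\tau\Gamma_1$ has no zeros. Wiener's Tauberian theorem \cite{W} says that the translates of such a function span a dense subspace of $L^1(\R^n)$. Hence $h=0$, a contradiction.
\end{proof}

The parameter $\tau$ lets us pass from invertibility to positivity by the following lemma, which rests on an argument of Krein and Lax \cite{Lax}. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:lax}
Let $P$ be a bounded operator on a real Banach space, symmetric with respect to a continuous inner product $(\cdot,\cdot)$. If $P+\tau$ is invertible for all $\tau\ge0$, then $(h,Ph)>0$ for all $h\ne0$.
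\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fit}]
Choose $\eta$ so that $\|DH(\nu)-DH(1)\|\le1/(2C_1)$ on $\B$. Then
\[
\nu\mapsto\nu-DH(1)^{-1}(H(\nu)-c_0)
\]
has Lipschitz constant at most $1/2$ on $\B$. By \eqref{eq:error} it maps $\B$ into itself when $\rho$ is large. Its unique fixed point $\nu_0$ satisfies $\|\nu_0-1\|_\infty\le2C_1\|H(1)-c_0\|_\infty$. Since $H(\nu)=c_0$ is equivalent to $F(\nu)=c_0$, this proves the first assertion.

By \eqref{eq:DS} the function $S$ is $C^2$ on $\U$. With the inner product $(h,h')=\int hRh'$ on $L^\infty$, its Hessian is
\[
D^2S(\nu)[h,h']=-\int h\,DF(\nu)h'=-(h,DH(\nu)h').
\]
So $DH(\nu)$ is symmetric for this inner product. By the choice of $\eta$, the operator $DH(\nu)+\tau$ is invertible for all $\nu\in\B$ and $\tau\ge0$. Lemma~\ref{lem:lax} now shows that $S$ is strictly concave on $\B$. By \eqref{eq:DS}, $\nu_0$ is a critical point of $S(\nu)+c_0\int\nu$, and so it is the unique maximizer.
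\end{proof}

\subsection{Harmonic embeddings}

We can now solve the embedding problem. Since every $M$ is $\rho$-flat after rescaling, the following applies to every closed manifold of dimension at least three.

\begin{corollary}\label{cor:embed}
For $n\ge3$ and $\eps\in(0,1)$ there is $\rho$ such that every $\rho$-flat $M$ has a smooth harmonic embedding
\[
u:M\to\Big\{y\in\R^N:\sum_ja_jy_j^2=n\Big\},\qquad 1<a_j<1+\eps,\qquad N\le C(n)\operatorname{vol}(M),
\]
with $(1-\eps)g\le u^*g_{\R^N}\le(1+\eps)g$. The embedding is equivariant for an orthogonal representation of the isometry group of $M$.
\end{corollary}

\begin{proof}
Put $u=(n/c_0)^{1/2}v_{\nu_0}$. By Proposition~\ref{prop:rel} it is a smooth harmonic map into an ellipsoid of the stated form. By uniqueness $\nu_0$ is invariant under isometries. Isometries therefore act orthogonally on its eigenspaces, which gives the equivariance. With $\chi_0=(1+\lambda)^{-2m}$, Lemma~\ref{lem:smooth} gives
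\[
N\le3^{2m}\int\nu_0(x)K^{\chi_0}_{\nu_0}(x,x)\le C(n)\operatorname{vol}(M).
\]

Now let $\chi(\lambda)=w(\lambda)/\lambda$, so that $\langle u(x),u(y)\rangle=(n/c_0)K^\chi_{\nu_0}(x,y)$. Since $\kappa_{\lambda\chi}(0)=c_0$, Lemma~\ref{lem:limit} shows that $u^*g_{\R^N}-g\to0$ uniformly as $\rho\to\infty$. It remains to prove that $u$ is injective.

Applying \eqref{eq:eigbd} to $\langle u,e\rangle$ for unit vectors $e$ bounds $u$ in $C^{1,1/2}(M;\R^N)$ independently of $M$ and $N$. By Taylor's formula there is $r_0=r_0(n,w)>0$ such that $u(x)\ne u(y)$ whenever $0<d(x,y)\le r_0$. For the other pairs, Lemma~\ref{lem:limit} gives
\[
|u(x)-u(y)|^2=\frac{2n}{c_0}\big(\kappa_\chi(0)-\kappa_\chi(d(x,y))\big)+o(1).
\]
The function $\kappa_\chi(0)-\kappa_\chi(r)$ is continuous, is positive for $r>0$, and tends to $\kappa_\chi(0)>0$ as $r\to\infty$. It is thus bounded below by a positive constant on $[r_0,\infty)$. So $u$ is injective for large $\rho$.
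\end{proof}

\section{Harmonic maps into prescribed ellipsoids}\label{sec:fixed}

The coefficients of the ellipsoid in Corollary~\ref{cor:embed} are eigenvalues of $\nu_0$, so they depend on $M$. We now prescribe them. A direct use of the implicit function theorem is obstructed by multiple eigenvalues and by linear relations among the $\varphi_j^2$. We use the maximizing property of $\nu_0$ instead.

\begin{theorem}\label{thm:main}
Let $M$ be a closed Riemannian manifold of dimension $n\ge3$ and let $\eps\in(0,1)$. There is $\delta>0$ with the following property. If $a\in(0,\infty)^N$ and every point of $[1,1+\eps]$ is within $\delta$ of some $a_i$, then there is a smooth harmonic map $M\to\Ell_a$ whose differential vanishes nowhere.
\end{theorem}

Rescale $M$ so that Theorem~\ref{thm:fit} applies, and keep it fixed. Put $\lambda_j^0=\lambda_j(\nu_0)$ and
\[
J=\{j:1\le\lambda_j^0\le1+\eps\}.
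\]
This is a finite interval of integers, and it is nonempty because $F(\nu_0)\ne0$. Choose $r\in(0,\eta/2)$ so small that
\begin{equation}\label{eq:gap}
\lambda_j(\nu)>1+\eps\quad\text{for all }j>\max J\text{ and all }\nu\in\B'=\{\nu:\|\nu-\nu_0\|_\infty\le r\}.
\end{equation}
Note that $\B'\subset\B$.

\subsection{A constrained maximization}

\begin{lemma}\label{lem:pareto}
If $\nu\in\B'$ satisfies $\int\nu\ge\int\nu_0$ and $\lambda_j(\nu)\ge\lambda_j^0$ for all $j\in J$, then $\nu=\nu_0$.
\end{lemma}

\begin{proof}
We have $f(\lambda_j(\nu))\ge f(\lambda_j^0)$ for every $j$. For $j\in J$ this is monotonicity of $f$. For $j<\min J$ the right side is the minimum of $f$, and for $j>\max J$ both sides vanish by \eqref{eq:gap}. So $S(\nu)\ge S(\nu_0)$, and the second assertion of Theorem~\ref{thm:fit} applies.
\end{proof}

Call $b=(b_j)_{j\in J}$ \emph{admissible} if its entries lie in $[1,1+\eps]$ and are strictly increasing. For admissible $b$ consider the problem
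\begin{equation}\label{eq:opt}
\operatorname*{maximize}_{\nu\in\B'}\ \int\nu\qquad\text{subject to}\qquad\lambda_j(\nu)\ge b_j\quad(j\in J).
\end{equation}
Optimizing eigenvalues over densities with pointwise bounds is a device used by Nadirashvili and Sire \cite{NS}. Here we show that the pointwise bounds play no role when $b$ is close to $\lambda^0=(\lambda_j^0)_{j\in J}$.

\begin{lemma}\label{lem:mult}
For admissible $b$ close to $\lambda^0$, problem \eqref{eq:opt} has a maximizer $\nu_b$, and $\nu_b\to\nu_0$ weak-$*$ as $b\to\lambda^0$. Let $\varphi_j$ be the eigenfunctions of $\nu_b$. There are numbers $c\ge0$ and $\theta_j\ge0$, with $c+\sum_{j\in J}\theta_j=1$ and with $\theta_j=0$ unless $\lambda_j(\nu_b)=b_j$, such that $\Phi=\sum_{j\in J}\theta_j\varphi_j^2$ satisfies
\begin{equation}\label{eq:bang}
\nu_b=\nu_0+r\ \text{ a.e.\ on }\{\Phi<c\},\qquad
\nu_b=\nu_0-r\ \text{ a.e.\ on }\{\Phi>c\}.
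\end{equation}
\end{lemma}

\begin{proof}
Put $s=\min_{j\in J}\lambda_j^0/b_j$, which tends to $1$ as $b\to\lambda^0$. The density $s\nu_0$ is feasible for $b$ close to $\lambda^0$. By (E2) the feasible set is weak-$*$ compact, so a maximizer exists, and $\int\nu_b\ge s\int\nu_0$. Every weak-$*$ limit of $\nu_b$ as $b\to\lambda^0$ satisfies the hypotheses of Lemma~\ref{lem:pareto} and so equals $\nu_0$.

Call $j\in J$ \emph{active} if $\lambda_j(\nu_b)=b_j$. For active $j$ we have $\lambda_{j+1}(\nu_b)>\lambda_j(\nu_b)$. This follows from $b_{j+1}>b_j$ if $j+1\in J$, and from \eqref{eq:gap} otherwise. Thus, for small $t$, the eigenvalue $\lambda_j(\nu_b+th)$ is the \emph{largest} of the branches issuing from $b_j$. By (E1), its right derivative at $t=0$ is at least $-b_j\int h\varphi_j^2$.

It follows that no $h\in\B'-\nu_b$ has both $\int h>0$ and $\int h\varphi_j^2<0$ for all active $j$. Otherwise $\nu_b+th$ would be feasible for small $t>0$ and would have a larger integral. So the convex set
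\[
\Big\{\Big(\int h,\ \big(-\textstyle\int h\varphi_j^2\big)_{j\text{ active}}\Big):h\in\B'-\nu_b\Big\}
\]
misses the open positive orthant. A separating hyperplane gives nonnegative numbers $c$ and $\theta_j$, not all zero, with $\int h(c-\Phi)\le0$ for all $h\in\B'-\nu_b$. We set $\theta_j=0$ for inactive $j$ and normalize. The inequality says that $\nu_b$ maximizes $\int\nu(c-\Phi)$ over $\B'$, which is \eqref{eq:bang}.
\end{proof}

\subsection{Removing the pointwise bounds}

\begin{lemma}\label{lem:const}
For all admissible $b$ sufficiently close to $\lambda^0$, we have $c>0$ and $\Phi\equiv c$ in Lemma~\ref{lem:mult}.
\end{lemma}

\begin{proof}
It suffices to show that every sequence $b\to\lambda^0$ has a subsequence along which the conclusion eventually holds. By \eqref{eq:eigbd} we may assume that $c$ and the $\theta_j$ converge and that the $\varphi_j$, $j\in J$, converge in $C^1$. The limits of the $\varphi_j$ are normalized eigenfunctions of $\nu_0$ with eigenvalues $\lambda_j^0$. Put
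\[
\Phi_1=\sum_j\theta_jb_j\varphi_j^2\ge\Phi,\qquad \Psi=\sum_j\theta_j|d\varphi_j|^2 .
\]
The functions $\Phi$, $\Phi_1$ and $\Psi$ converge uniformly. We mark limits with the superscript $\infty$.

Suppose $\Phi^\infty\ne c^\infty$ at some point. By \eqref{eq:bang}, on a fixed ball around that point $\nu_b-\nu_0$ is eventually equal to one of the constants $r$ and $-r$. This contradicts $\nu_b\to\nu_0$ weak-$*$. So $\Phi^\infty\equiv c^\infty$. Integrating against $\nu_0$ gives $\sum\theta_j^\infty=c^\infty\int\nu_0$, and the normalization forces $c^\infty>0$.

Applying \eqref{eq:lap} to $\Phi^\infty$ gives $\Psi^\infty=\nu_0\Phi_1^\infty$. Applying it to $\Phi$ then gives
\[
\Delta\Phi=2\nu_b\Phi_1-2\Psi=2(\nu_b-\nu_0)\Phi_1+o(1)\qquad\text{in }L^\infty .
\]
Eventually $\Phi_1\ge c^\infty/2$. By \eqref{eq:bang}, we then have $\Delta\Phi>0$ a.e.\ on $\{\Phi<c\}$ and $\Delta\Phi<0$ a.e.\ on $\{\Phi>c\}$ far enough along the sequence. If either of these open sets were nonempty, we would obtain
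\[
0\le\int|d\Phi|^2=\int(\Phi-c)\,\Delta\Phi<0 .
\]
Hence $\Phi\equiv c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The entries of $\lambda^0$ are nondecreasing and lie in $[1,1+\eps]$. So the admissible vectors covered by Lemma~\ref{lem:const} include a nonempty open subset of $(1,1+\eps)^J$. If $\delta$ is small, this open set contains a vector $b$ all of whose entries occur among the $a_i$. These entries are distinct, so they correspond to distinct coordinates of $\R^N$. Lemmas~\ref{lem:const} and~\ref{lem:harm} give smooth functions $u_j$, indexed by the active $j$, with $\sum b_ju_j^2=1$, with $\Delta u_j=\nu_bb_ju_j$, and with $du$ nowhere zero. Setting all other coordinates equal to zero gives the required map into $\Ell_a$.
\end{proof}

This solves the smooth existence problem.

\begin{corollary}\label{cor:seq}
Fix $\eps\in(0,1)$ and let
\[
\Ell^{(N)}=\Big\{y\in\R^{N+1}:\sum_{i=0}^N\Big(1+\frac{\eps i}{N}\Big)y_i^2=1\Big\}.
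\]
The sectional curvatures of $\Ell^{(N)}$ lie in $[(1+\eps)^{-1},(1+\eps)^2]$. Every closed Riemannian manifold of dimension at least three has a smooth nonconstant harmonic map into $\Ell^{(N)}$ for all sufficiently large $N$.
\end{corollary}

\begin{proof}
The second assertion is Theorem~\ref{thm:main}. For the first, let $A$ be the diagonal matrix of coefficients. The second fundamental form at $y$ is the restriction of $A/|Ay|$ to the tangent space, and $1\le|Ay|^2\le1+\eps$. The principal curvatures therefore lie in $[(1+\eps)^{-1/2},1+\eps]$, and the Gauss equation gives the bound.
\end{proof}

\section{Conclusions}

We have shown that the dimension threshold in the existence theory of smooth harmonic maps into spheres disappears for almost round ellipsoids with many distinct axes. The argument has two parts. Positivity of one Fourier multiplier gives a nearly constant density whose spectral embedding lies exactly on an ellipsoid. The same positivity makes this density a strict local maximizer, and this allows the axes to be prescribed.

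The round sphere corresponds to a band of width zero, and our constants are not uniform as $\eps\to0$. Whether every closed manifold of dimension at least seven has a smooth nonconstant harmonic map into a round sphere is therefore not decided here. It would also be interesting to make $\delta$ in Theorem~\ref{thm:main} effective, and to obtain embeddings into prescribed ellipsoids.

\appendix
\section{Additional proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:smooth}}

The heat semigroup is a contraction on each $L^p$. Interpolating with (G1) bounds its norm from $L^p$ to $L^q$, for $p\le q$, by $(Ct^{-n/2}e^{t/2})^{1/p-1/q}$. Hence $R=\int_0^\infty e^{-t}e^{-t\Delta}dt$ is bounded from $L^p$ to $L^q$ when $0\le1/p-1/q\le1/n$. By (G2) it is also bounded from $L^\infty$ to $C^{1,1/2}$. All bounds depend only on $n$.

For $\nu\in\U$ put
\[
R_\nu=(\Delta+\nu)^{-1}=R\sum_{l\ge0}\big((1-\nu)R\big)^l .
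\]
The series shows that $R_\nu$ has the same mapping properties as $R$. In each of the corresponding operator norms it is a smooth function of $\nu$, with uniformly bounded first and second derivatives. The same is then true of
\[
A_\nu=\nu^{1/2}R_\nu\nu^{1/2}:L^2\to L^2,\qquad
T_\nu=(R_\nu\nu)^m\nu^{-1/2}:L^2\to C^{1,1/2}.
\]
In $T_\nu$, the first $n$ resolvents take $L^2$ to $L^\infty$ and the last takes $L^\infty$ to $C^{1,1/2}$.

The functions $e_j=\nu^{1/2}\varphi_j$ form an orthonormal basis of $L^2$, and
\[
A_\nu e_j=(1+\lambda_j)^{-1}e_j,\qquad T_\nu e_j=(1+\lambda_j)^{-m}\varphi_j .
\]
The second identity gives \eqref{eq:eigbd}. Define $t_\nu(x)\in L^2$ by $(T_\nu h)(x)=\langle h,t_\nu(x)\rangle$. Taking suprema over unit vectors $h$ shows that this identifies bounded operators $L^2\to C^{1,1/2}$ with elements of $C^{1,1/2}(M;L^2)$, with comparable norms. Expanding in the basis $e_j$ gives
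\begin{equation}\label{eq:factor}
K^\chi_\nu(x,y)=\langle t_\nu(x),\psi(A_\nu)t_\nu(y)\rangle .
\end{equation}

Extend $\psi$ to a $C^4$ function supported in $[-1,2]$ with comparable norm. Then $\int(1+s^2)|\hat\psi(s)|\,ds\le C\|\chi\|$. For bounded self-adjoint $A$ we have $\psi(A)=(2\pi)^{-1}\int\hat\psi(s)e^{isA}ds$. By Duhamel's formula the $l$th derivative of $A\mapsto e^{isA}$ in self-adjoint directions has norm at most $|s|^l$. So $A\mapsto\psi(A)$ is $C^2$ in operator norm, with bounds $C\|\chi\|$. The lemma now follows from \eqref{eq:factor} and the product rule. \qed

\subsection{Proof of Lemma~\ref{lem:limit}}

The kernel of $R^l$ is
\[
G_l(x,y)=\frac1{(l-1)!}\int_0^\infty t^{l-1}e^{-t}p_t(x,y)\,dt\ \ge0 .
\]
By (G1), (G3) and dominated convergence, $G_l(x,y)\to\Gamma_l(x-y)$ in limit charts for $x\ne y$, and also for $x=y$ if $l>n/2$. By (G1), $G_l(x,y)\to0$ as $d(x,y)\to\infty$, uniformly in the manifold.

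\paragraph{First assertion}
By Lemma~\ref{lem:smooth} we may assume $\nu_i=1$. Both expressions in the assertion are linear in $\chi$ and bounded by $C\|\chi\|$, so by density we may also assume $\chi=(1+\lambda)^{-l}$ with $l\ge2m$. Then $K^\chi_1=G_l$. These kernels are bounded in $\mathcal X$. By the Arzel\`a--Ascoli theorem they converge locally uniformly in any limit charts, together with their mixed derivatives. On the diagonal,
\[
\partial_{x_a}\partial_{y_b}\Gamma_l(x-y)=(2\pi)^{-n}\int\xi_a\xi_b\,\chi(|\xi|^2)\,d\xi=\tfrac1n\kappa_{\lambda\chi}(0)\delta_{ab}.
\]
The centers of the charts are arbitrary, and both $G_l$ and $\Gamma_l$ are uniformly small at large distances. So the convergence is uniform.

\paragraph{Second assertion}
Put $F^\chi(\nu)(x)=K^\chi_\nu(x,x)$. We prove the assertion for every profile $\chi$ in place of $w$, with $W=\lambda\chi$ and a kernel $k_\chi$.

First let $\chi=(1+\lambda)^{-l}$ with $l\ge2m$. Then $K^\chi_\nu$ is the kernel of $R_\nu(\nu R_\nu)^{l-1}$. The derivative of this operator at $\nu=1$ in the direction $h$ is
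\begin{equation}\label{eq:deriv}
\sum_{a=1}^{l-1}R^ahR^{l-a}-\sum_{a=1}^{l}R^ahR^{l+1-a}.
\end{equation}
In each term $R^ahR^b$ one exponent, say $b$, is at least $m$. So $G_b$ is continuous, and $x\mapsto G_a(x,\cdot)$ is continuous into $L^1$ by (G2). The term therefore has a continuous kernel, whose value at $(x,x)$ is
\[
\int G_a(x,z)G_b(x,z)h(z)\,dz .
\]

Fix $x$ in the limit charts. The nonnegative functions $G_a(x,\cdot)G_b(x,\cdot)$ converge almost everywhere to $(\Gamma_a\Gamma_b)(x-\cdot)$. Their integrals over $M_i$ equal $G_{a+b}(x,x)$, which tends to $\Gamma_{a+b}(0)=\int\Gamma_a\Gamma_b$. By the lemmas of Fatou and Scheff\'e, the mass outside the charts tends to zero and the convergence holds in $L^1$. Hence $DF^\chi(1)h_i(x)\to(k_\chi*h)(x)$, where
\[
k_\chi=\sum_{a=1}^{l-1}\Gamma_a\Gamma_{l-a}-\sum_{a=1}^{l}\Gamma_a\Gamma_{l+1-a}.
\]
The same argument applied to $G_1(x,\cdot)$, which has integral one, gives $Rh_i\to\Gamma_1*h$.

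To compute $\hat k_\chi$, put $\alpha=(1+\lambda)^{-1}$ and $\beta=(1+\mu)^{-1}$. Then $W(\lambda)=\alpha^{l-1}-\alpha^l$ and $\alpha-\beta=\alpha\beta(\mu-\lambda)$, so
\[
\frac{W(\lambda)-W(\mu)}{\mu-\lambda}=\sum_{a=1}^{l-1}\alpha^a\beta^{l-a}-\sum_{a=1}^{l}\alpha^a\beta^{l+1-a}.
\]
The Fourier transform of $\Gamma_a\Gamma_b$ at $q$ is $(2\pi)^{-n}\int(1+|\xi|^2)^{-a}(1+|\xi+q|^2)^{-b}d\xi$. This proves \eqref{eq:symbol} for these profiles, and by linearity for their span.

For $\chi$ in the span, apply the convergence just proved to continuous compactly supported $h$. The bound $\|DF^\chi(1)h_i\|_\infty\le C\|\chi\|$ of Lemma~\ref{lem:smooth} then gives $\|k_\chi\|_{L^1}\le C\|\chi\|$. So $\chi\mapsto k_\chi$ extends continuously to all profiles, and by the same two bounds the convergence extends with it. Formula \eqref{eq:symbol} extends as well, since $|W'(\lambda)|\le C\|\chi\|(1+\lambda)^{-2m}$ makes its right side continuous in $\chi$ for each $q$. Taking $\chi=w$ completes the proof. \qed

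\subsection{Proof of Lemma~\ref{lem:lax}}

Write $\|\cdot\|$ for the Banach norm and $|h|=(h,h)^{1/2}\le C\|h\|$. Let $Q$ be bounded and symmetric, and let $|h|=1$. Then $|Qh|^2=(h,Q^2h)\le|Q^2h|$. Iterating gives
\[
|Qh|^{2^l}\le|Q^{2^l}h|\le C\|Q\|^{2^l}\|h\|,
\]
and letting $l\to\infty$ gives $|Qh|\le\|Q\|$. So $Q$ extends to a bounded self-adjoint operator on the Hilbert space completion. Apply this to $P$ and to $(P+\tau)^{-1}$ for each $\tau\ge0$. The extension of $P$ then has no spectrum in $(-\infty,0]$, so it is positive definite. \qed

\end{document}
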